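\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Conformal mapping onto circle domains]{Conformal mapping onto circle domains in nearly linear complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the conformal map of a bounded polygonal domain of arbitrary connectivity onto a circle domain can be computed to accuracy $\eps$ in an expected number of $n\log^{\cO(1)}(n\Delta/\eps)$ operations. Here $n$ is the number of vertices, and $\Delta$ is the ratio of the diameter to the smallest feature of the input. The radii and the derivative of the map are obtained with relative error $\eps$, even when they are exponentially small. The method minimizes a convex functional of the logarithm of the derivative, using a planar network problem as a nonlinear preconditioner.
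\end{abstract}

\maketitle

\section{Introduction}
This paper gives an algorithm of nearly linear complexity for Koebe's circle domain theorem, the counterpart of the Riemann mapping theorem for multiply connected domains. No bound is assumed on the number of holes, or on the separation of the circles in the image.

Let $\Omega\subset\C$ be a bounded domain whose boundary consists of disjoint simple closed polygons $\Gamma_1,\dots,\Gamma_m$ with $n$ vertices in total, and let $z_0\in\Omega$. By Koebe's theorem \cite{Koebe}, there is a unique conformal map $F$ of $\Omega$ onto a \emph{circle domain}, i.e., the complement in the Riemann sphere of disjoint closed discs $\overline B(c_i,r_i)$, with
\[
F(z)=\frac{1}{z-z_0}+\cO(|z-z_0|)\quad(z\to z_0).
\]
Any other conformal map of $\Omega$ onto a circle domain differs from $F$ by a M\"obius transformation. Let $S$ consist of the vertices and of $z_0$. We scale the input such that
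\begin{equation}\label{scaling}
\dist(a,E)\geq 1\quad\text{for all $a\in S$ and all sides $E\not\ni a$ of $\Omega$},
\end{equation}
and we let $\Delta\geq\diam\Omega$, so that $\Delta\geq2$. For an input with integer coordinates in $[-U,U]$ one can take $\Delta=8U^2$.

Our main result, Theorem~\ref{main}, is that an expected number of
\[
n\log^{\cO(1)}(n\Delta/\eps)
\]
operations suffices to find all centres $c_i$ with absolute error $\eps$, and all radii $r_i$ with \emph{relative} error $\eps$. After that, $F(z)$ with absolute error $\eps$, and $F'(z)$ with relative error $\eps$, are available at polylogarithmic cost per point. In particular, one obtains the circles and the prevertices, which are the unknown parameters in the multiply connected Schwarz--Christoffel formulas of \cite{DEP,Crowdy}.

For simply connected polygons, Bishop \cite{Bishop} proved that the Riemann map can be computed with quasiconformal error $\eps$ in $\cO(n\log\frac1\eps\log\log\frac1\eps)$ operations. For $m=1$ that bound is better than ours, and it does not involve $\Delta$. It rests on an explicit initial guess of uniformly bounded distortion, whose construction uses simple connectivity.

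For $m>1$, the classical method is Koebe's iteration, in which the boundary components are made round one after the other. It converges linearly, but the known rate depends on the separation of the unknown circles, and tends to $1$ when two of them approach each other \cite[Sect.~17.7]{Henrici}. Andreev, Daniel and McNicholl \cite{ADM} derived a computable error bound for this iteration, and Nasser \cite{Nasser} gave an implementation in which one sweep has nearly linear cost in the number of boundary nodes. For the discrete analogue, the circle packing of a planar graph, Dong, Lee and Quanrud \cite{DLQ} obtained the bound $\widetilde\cO(n\log(R/\eps))$ by convex minimization in the logarithms of the radii. Here $R$ is the ratio of the largest to the smallest radius. In our setting that ratio can be exponential in $\Delta$, because $|F'|$ decays exponentially along a narrow channel. This effect is known as \emph{crowding}. We are not aware of an earlier bound for the circle domain map that is even polynomial in $n$, $\log\Delta$ and $\log\frac1\eps$.

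To avoid crowding, we take $v=\log|F'|$ as the unknown. Variational characterizations of circle domain maps in terms of this function go back to Schiffer and Hawley \cite{SH}, and our functional is a discrete version of the convex functional of Osgood, Phillips and Sarnak \cite{OPS}. We discretize it by high order elements on a geometrically graded partition, cf.\ \cite{GB}, which is derived from the nonobtuse triangulation of Bern, Mitchell and Ruppert \cite{BMR}. In the spirit of low order preconditioning \cite{Orszag,BHV}, the Dirichlet energy is then equivalent to the energy of a weighted planar graph. The nonlinear terms fit into the same graph after adding one vertex for each circle, and this preserves planarity. As a consequence, polylogarithmically many calls of the planar minimum cost flow algorithm from \cite{DGG} suffice, and no good initial guess is needed.

\subsection{Outline}
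Sect.~\ref{sec:analysis} contains estimates for $v$ that do not depend on the image domain. In Sect.~\ref{sec:discrete} we set up a discrete minimization problem, and show that it is consistent and stable. Its iterative solution is the topic of Sect.~\ref{sec:solver}. In Sect.~\ref{sec:recovery} we recover $F$, and prove the main theorem.

\subsection{Notation}
Essentially as in \cite{Bishop}, an \emph{operation} is an exact arithmetic operation, a comparison, or an evaluation of the (complex) exponential or logarithm. Rounding is not an operation, and will be done by bisection.

We write $A\lesssim B$ when $A\leq CB$ for an absolute constant $C$, and $A\eqsim B$ when $A\lesssim B\lesssim A$. Given $\eps\in(0,\frac12)$, we set
\begin{equation}\label{parameters}
p:=2\lceil K\log_2(n\Delta/\eps)\rceil,\qquad\delta:=2^{-p},
\end{equation}
where $K$ is a large absolute constant. By $A\approx B$ we mean that $p^{-C}B\leq A\leq p^CB$. The letter $P$ stands for $(n\Delta p)^C$. In both cases, $C$ is an absolute constant that is independent of $K$, and that may change at each occurrence. For fixed $c>0$ and $C$, it holds that $P\delta^c\leq\eps$ once $K$ is large enough. We use this a fixed finite number of times, which determines $K$.

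\section{The logarithm of the derivative}\label{sec:analysis}
\subsection{Geometry of $\Omega$}
For $z\in\Ob$, let $\rho(z)$ be the length of the shortest path in $\Ob$ from $z$ to $S$. By \eqref{scaling}, the points of $S$ have mutual distance at least $1$, and $B(z_0,1)\subset\Omega$. For a vertex $a$, the set $B(a,1)\cap\Omega$ is a sector, whose angle we denote by $\alpha_a$. We put
\[
\beta_a:=\pi/\alpha_a-1\quad(a\in S\setminus\{z_0\}),\qquad\alpha_{z_0}:=2\pi,\qquad\beta_{z_0}:=-2.
\]

\begin{lemma}\label{geometry}
It holds that $\alpha_a\geq1/\Delta$. For $z\in\Ob\setminus S$, the disc $B_z:=\overline B(z,\frac{\rho(z)}{4\Delta})$ meets at most one side. The set $B_z\cap\Ob$ is convex, contains a closed half of $B_z$, and is disjoint from $S$.
\end{lemma}

\begin{proof}
If two sides with common vertex $a$ enclose an acute angle $\alpha$, then the other endpoint of the shorter side is within distance $\Delta\sin\alpha$ of the longer one. So $\sin\alpha\geq1/\Delta$, which shows the first claim. It also shows that points $q,q'$ on two sides with common vertex $a$ satisfy $|q-q'|\geq|q-a|/\Delta$, this being trivial for other angles. Disjoint sides have distance at least $1$, and $\rho\leq\Delta$ on $\partial\Omega$. Hence $|q-q'|\geq\rho(q)/\Delta$ whenever $q,q'$ lie on different sides.

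If $B_z$ meets $\partial\Omega$, let $q\in\partial\Omega$ be nearest to $z$. Then $\rho(q)\geq\frac78\rho(z)$, so the distance from $q$ to any other side exceeds $\diam B_z$. The remaining claims follow.
\end{proof}

\subsection{Boundary condition and regularity}
The map $F$ extends to a homeomorphism of the closures, and we number the circles such that $F(\Gamma_i)=\partial B(c_i,r_i)$. By Schwarz reflection, the harmonic function $v=\log|F'|$ is smooth on $\Ob\setminus S$, and $v_x-\mathrm{i}v_y=F''/F'$.

Let $\nu$ be the outward normal, and traverse a side of $\Gamma_i$ with $\Omega$ on the left. By the Cauchy--Riemann equations, $\arg F'$ changes at rate $\partial_\nu v$. The image point runs clockwise through a circle of radius $r_i$ with speed $e^v$. Therefore
\begin{equation}\label{bc}
\partial_\nu v=-e^v/r_i\ \text{ on }\Gamma_i\setminus S,\qquad\int_{\Gamma_i}\partial_\nu v=-2\pi.
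\end{equation}

We need two classical facts, see \cite[Ch.~1]{Pommerenke}. If $f$ is holomorphic and injective on $B(z,r)$, then $|f''(z)/f'(z)|\leq4/r$. Secondly, the values omitted by a univalent function $\zeta+\cO(1/\zeta)$ on $\{|\zeta|>1\}$ have modulus at most $2$. Applying the latter to $tF(z_0+t/\zeta)$ for $0<t\leq1$ gives
\begin{equation}\label{sizeF}
|F(z)|\leq2\max(1,|z-z_0|^{-1})\quad(z\in\Ob),\qquad\overline B(c_i,r_i)\subset\overline B(0,2).
\end{equation}

The next proposition shows that $v$ is analytic on the scale $\rho$, however narrow the domain may be.

\begin{proposition}\label{continuation}
For $z\in\Ob\setminus S$, the germ of $F$ at $z$ extends to a holomorphic function $F_z$ on $B(z,\rho(z)/2)$, with $F_z'\neq0$ and
\[
|F_z''/F_z'|\leq32\Delta/\rho(z),\qquad|F_z|\leq4\max(1,|z-z_0|^{-1}).
\]
\end{proposition}

\begin{proof}
Glue two copies of $\Ob\setminus S$ along their sides. This gives a flat surface with a length preserving projection $\Pi$ onto $\Ob\setminus S$. Its exponential map at $z$ is a local isometry defined on a disc of radius $\rho(z)$, which we identify with $B(z,\rho(z))$. By reflection, $F$ can be continued along any path in the surface, and so the monodromy theorem defines $F_z$.

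Each branch has the form $R\circ F\circ\Pi$, where $R$ is a product of inversions in the circles. After cancelling equal neighbouring factors, $R$ is either the identity, or it maps $F(\Ob)$ into the closed disc that belongs to its leftmost factor. So no branch has a pole.

Consider a point of $B(z,\rho(z)/2)$, and let $q\in\Ob$ be its projection. Then $\rho(q)\geq\rho(z)/2$. On the disc of radius $\rho(q)/(4\Delta)$ around this point, Lemma~\ref{geometry} shows that the branch is, up to a product of inversions, given by $F|_{B_q\cap\Ob}$ extended by at most one reflection. This extension is injective, because the reflected part is mapped to the inside of a circle. We conclude that $F_z'\neq0$, and that the first bound holds.

If $|q-z_0|<1$, then the distance $d\geq\rho(z)$ in $\Ob$ from $z$ to $z_0$ satisfies $d\leq d/2+|q-z_0|$. Hence $|q-z_0|\geq|z-z_0|/2$, and the second bound follows from \eqref{sizeF}.
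\end{proof}

\begin{lemma}\label{corner}
Let $a\in S$, and $z\in\Ob$ with $0<|z-a|\leq\frac14$. Then
\[
\Big|\frac{F''(z)}{F'(z)}-\frac{\beta_a}{z-a}\Big|\lesssim\Delta|z-a|^{-1/2},
\]
and, for $a\neq z_0$, $|F(z)-F(a)|\lesssim|z-a|^{1/2}$.
\end{lemma}

\begin{proof}
For a vertex $a$, let $\zeta$ be a rotated branch of $(z-a)^{\pi/\alpha_a}$ that maps $B(a,1)\cap\Omega$ onto the upper half of the unit disc. Then $F=\Phi\circ\zeta$, where by reflection $\Phi$ is holomorphic and injective on the unit disc. Since $\pi/\alpha_a\geq\frac12$, we have $|\zeta|\leq\frac12$, and so $|\Phi''/\Phi'|\leq8$, when $|z-a|\leq\frac14$. Now use $\zeta''/\zeta'=\beta_a/(z-a)$ and $|\zeta'|\leq\pi\Delta|z-a|^{-1/2}$. By \eqref{sizeF}, $|\Phi|\leq4$ for $|\zeta|<2^{-\pi/\alpha_a}$, so the second estimate follows from the Schwarz lemma.

The function $F''/F'+2/(z-z_0)$ is holomorphic on $B(z_0,1)$. On the circle $|z-z_0|=\frac12$, and thus inside it, its modulus is $\lesssim\Delta$ by Proposition~\ref{continuation}.
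\end{proof}

\section{Discretization}\label{sec:discrete}
\subsection{Construction of the partition}
For each $a\in S$, we divide the angle $\alpha_a$ into four equal parts, and remove from each part the isosceles triangle with apex $a$ and legs of length $\delta$. The closure of what remains is a connected polygonal region $\Omega_\delta$ with $5n+4$ vertices, on which $\rho\geq\delta/\sqrt2$. Its boundary consists of the sets $\Gamma_i^\delta:=\Gamma_i\cap\Omega_\delta$, and, for $a\in S$, of the union $\sigma_a$ of the bases of the four triangles.

By \cite{BMR}, a polygonal region with holes and $k$ vertices has a conforming partition into $\cO(k)$ triangles without obtuse angles, which can be found in $\cO(k\log^2k)$ operations. Let $\cT_0$ be such a partition of $\Omega_\delta$. We will not assume any lower bound on its angles or edge lengths.

\begin{proposition}\label{mesh}
In $\cO(np^2)$ operations one can construct a conforming partition $\cT$ of $\Omega_\delta$ into $\cO(np^2)$ triangles, such that each $T\in\cT$ has an angle in $[\frac\pi3,\frac\pi2]$, and
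\begin{equation}\label{graded}
h_T:=\diam T\leq\rho(z)/8\quad(z\in T).
\end{equation}
\end{proposition}

\begin{proof}
For $z\in T_0\in\cT_0$, let $\rho_0(z)$ be the distance from $z$ to the nearest vertex of $T_0$. On an edge, this is the distance to the nearer endpoint, because the third vertex lies outside the open disc that has this edge as a diameter. So $\rho_0$ is well defined, and it is $1$-Lipschitz along paths in $\Omega_\delta$. It vanishes at the vertices of $\sigma_a$, so that $\rho_0\leq\delta/\sqrt2\leq\rho$ on $\sigma_a$. Since any path from $\Omega_\delta$ to $S$ leaves $\Omega_\delta$ through some $\sigma_a$, we have $\rho_0\leq\rho$ on $\Omega_\delta$.

Subdivide $[0,1]$ by the points $\frac12(\frac{40}{41})^k$ and $1-\frac12(\frac{40}{41})^k$ for $k=0,1,\dots$, stopping as soon as the outer intervals have length at most $\delta/(64\Delta)$. This gives $\cO(p)$ intervals, and an interval that contains $x$ has length at most $\frac1{40}\min(x,1-x)+\frac{\delta}{64\Delta}$.

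Write $T_0=\{z_1+xe_1+ye_2\colon x,y\geq0,\ x+y\leq1\}$, where $z_1$ is the vertex with the largest angle. This angle lies in $[\frac\pi3,\frac\pi2]$. Use the above subdivision for both $x$ and $y$, and cut each cell along its diagonal of negative slope in the $(x,y)$-plane. By symmetry of the subdivision, the edge $x+y=1$ is a union of such diagonals, and all edges of $\cT_0$ are divided in the same proportions. So we obtain a conforming partition, and each triangle inside $T_0$ inherits the angle at $z_1$.

Since the vertices of $T_0$ have coordinates in $\{0,1\}$, a point $z$ with coordinates $(x,y)$ satisfies $\rho_0(z)\geq\frac{\sqrt3}{2}\min(x,1-x)|e_1|$, and likewise for $y$. So a cell that contains $z$ has diameter at most $\frac{\rho_0(z)}{10\sqrt3}+\frac{\delta}{32}\leq\frac{\rho(z)}8$.
\end{proof}

\subsection{The finite element space and its graph}
The Gauss--Lobatto rule on $[0,1]$ has symmetric nodes $0=s_0<\dots<s_p=1$ and positive weights $\omega_j$, and it is exact for degree $2p-1$. The squares of its Lagrange basis polynomials sum to at most $1$ \cite{Fejer}. In $p^{\cO(1)}$ operations we compute the nodes and weights to $\cO(p)$ binary digits, keeping the symmetry and the endpoints, and from here on $s_j$ and $\omega_j$ denote these approximations. By Markov's inequality, we can do so such that
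\begin{equation}\label{quadrature}
\Big|\int_0^1g-\sum_j\omega_jg(s_j)\Big|\leq\delta\|g\|_\infty\quad(\deg g\leq2p-1),
\end{equation}
and $\|g\|_\infty\approx\max_j|g(s_j)|$ for $\deg g\leq p$. For a union $E$ of edges of $\cT$, we denote by $Q_E$ the corresponding composite rule for $\int_E$.

Let $T\in\cT$ have vertices $z_1,z_2,z_3$, with shortest edge $[z_2,z_3]$ of length $b_T$. The angles at $z_2$ and $z_3$ then lie in $[\frac\pi4,\frac{2\pi}3]$, and $|T|\eqsim b_Th_T$. We use the collapsed (Duffy) coordinates
\[
\chi_T(s,t):=z_1+t(z_2-z_1)+st(z_3-z_2)\quad(s,t\in[0,1]).
\]
Let $V$ be the space of continuous functions $w$ on $\Omega_\delta$ for which each $w\circ\chi_T$ is a polynomial of degree at most $p$ in each variable. Its restriction to $T$ contains the polynomials of degree $p$. The values at the \emph{nodes} $\chi_T(s_j,s_k)$ are degrees of freedom for $V$, and we write $I$ for the nodal interpolator.

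In each $T$, we join nodes that are consecutive in the $t$-direction by a \emph{link} $e$ of weight $\lambda_e:=b_T/h_T$. Distinct nodes that are consecutive in the $s$-direction are joined by a link of weight $\lambda_e:=h_T/b_T$. The result is a connected planar graph with $\cO(np^4)$ links, where those on interior edges occur twice. Orienting the links arbitrarily, we write $d_ew$ for the difference of $w$ along $e$, and set
\[
\cE(w):=\sum_e\lambda_e(d_ew)^2.
\]
From here on, $\|\cdot\|$ denotes the norm on $L_2(\Omega_\delta)$.

\begin{lemma}\label{equivalence}
For $w\in V$ and $T\in\cT$, let $D_s$ and $D_t$ be the maxima of $|d_ew|$ over the links of $T$ in the $s$- and $t$-direction. Then
\begin{equation}\label{local}
|T|^{-1/2}\|\nabla w\|_{L_2(T)}\approx\|\nabla w\|_{L_\infty(T)}\approx D_t/h_T+D_s/b_T.
\end{equation}
Consequently, for some $\kappa=p^C$,
\begin{equation}\label{spectral}
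\kappa^{-1}\cE(w)\leq\|\nabla w\|^2\leq\kappa\,\cE(w)\quad(w\in V).
\end{equation}
\end{lemma}

\begin{proof}
We have $|\partial_t\chi_T|\eqsim h_T$ and $|\partial_s\chi_T|=tb_T$, and the sine of the angle between these vectors is at least $1/\sqrt2$. With $\hat w:=w\circ\chi_T$, it follows that
\[
|\nabla w|\circ\chi_T\eqsim|\partial_t\hat w|/h_T+|\partial_s\hat w|/(tb_T).
\]
The Jacobian of $\chi_T$ is $2|T|t$, and $\partial_s\hat w/t$ is a polynomial since $\hat w(\cdot,0)$ is constant.

A polynomial $g$ of degree $p$ in each variable satisfies $|g|\geq\frac12\|g\|_\infty$ on a subsquare with side $\gtrsim p^{-2}$, by Markov's inequality. Hence $\|g\|_\infty^2\approx\|tg\|_\infty^2\approx\int g^2t\,ds\,dt$. So the first two quantities in \eqref{local} are $\approx\|\partial_t\hat w\|_\infty/h_T+\|\partial_s\hat w\|_\infty/b_T$.

Clearly $D_s\leq\|\partial_s\hat w\|_\infty$. Conversely, the nodal values of $\hat w(s,t)-\hat w(0,t)$ are bounded by $pD_s$, so that Markov's inequality gives $\|\partial_s\hat w\|_\infty\leq p^CD_s$. The same applies to $D_t$. Squaring \eqref{local}, multiplying by $|T|$, and summing over $T$ yields \eqref{spectral}.
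\end{proof}

Although the triangles can be arbitrarily thin, the energy controls the oscillation $\osc w:=\max_{\Omega_\delta}w-\min_{\Omega_\delta}w$. It is essential that the constant contains no power of $1/\delta$.

\begin{lemma}\label{oscillation}
For $w\in V$, it holds that $\osc w\leq P\|\nabla w\|$.
\end{lemma}

\begin{proof}
Let $\theta_T$ be the direction of the longest edge of $T$. Suppose that a segment $[z,z']\subset\Omega_\delta$ with direction $\theta$ meets $T$ in a set of length $\ell_T\leq h_T$. The width of $T$ perpendicular to $\theta$ is at least $h_T|\sin(\theta-\theta_T)|$, so that $|T|\geq\frac12\ell_T^2|\sin(\theta-\theta_T)|$. By \eqref{local},
\[
|w(z)-w(z')|\leq\sum_T\ell_T\|\nabla w\|_{L_\infty(T)}\leq P\|\nabla w\|\sum_T|\sin(\theta-\theta_T)|^{-1/2}.
\]
For a convex $D\subset\Omega_\delta$ and $z\in D$, we average over $z'\in D$ using polar coordinates around $z$. This shows that the oscillation of $w$ on $D$ is at most $P\|\nabla w\|(\diam D)^2/|D|$.

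Since $\Omega_\delta$ is connected, it remains to cover it by at most $P$ closed convex subsets with $(\diam D)^2/|D|\leq P$. In each of the four parts of the angle at $a\in S$, take the trapezoids between the chords at radii $2^{-k-1}$ and $2^{-k}$, for $2\leq k<p$. They cover $\Omega_\delta\cap B(a,\frac18)$, and satisfy $(\diam D)^2/|D|\lesssim\Delta$. With $r:=1/(32\Delta)$, the remainder is covered by the sets $\overline B(z,r)\cap\Ob$, where $z$ runs through a maximal $r$-separated subset of $\{z\in\Ob\colon\dist(z,S)\geq\frac18\}$. There are $\cO(\Delta^4)$ of them. By Lemma~\ref{geometry}, each is convex and contains a half disc of radius $r$.
\end{proof}

\begin{lemma}\label{approximation}
For every link $e$ we have $\lambda_e|d_ev|\leq4\Delta$. Moreover, $\|\nabla v\|\leq P$,
\[
\|\nabla(v-Iv)\|+\|v-Iv\|_\infty\leq P\delta,
\]
and $|\int_E\phi\,\partial_\nu v-Q_E(\phi\,\partial_\nu v)|\leq P\delta\|\phi\|_\infty$ for all $\phi\in V$ and all edges $E\subset\partial\Omega_\delta$.
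\end{lemma}

\begin{proof}
Fix $z\in T\in\cT$. Then $T\subset\overline B(z,\rho(z)/8)$, and $F_z=F$ on $T$. Proposition~\ref{continuation} gives $|\nabla v|\leq4\Delta/h_T$ on $T$, which implies the first two claims.

By truncating the Taylor series of $\log F_z'$, we find a real polynomial $q$ of degree $p$ with $\|\nabla(v-q)\|_{L_\infty(T)}\lesssim\Delta4^{-p}/h_T$. The links in the $s$- and $t$-direction have lengths at most $b_T$ and $h_T$, so \eqref{local} shows that $\|\nabla Ig\|_{L_\infty(T)}\leq P\|\nabla g\|_{L_\infty(T)}$ for Lipschitz $g$. Taking $g=v-q$, we get $|\nabla(v-Iv)|\leq P\delta/h_T$ on $T$, and thus the third claim. For the last one, replace $v$ by $q$, and apply \eqref{quadrature} to $\phi\,\partial_\nu q$.
\end{proof}

\subsection{The discrete minimization problem}
We call a link \emph{stiff} when $\lambda_e>1/\delta$, and we define
\begin{gather*}
X:=\{(w,y)\in V\times\R^m\colon y_1=0,\ d_ew=0\text{ for all stiff }e\},\\
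\|(w,y)\|_X:=\|\nabla w\|+\|w\|_\infty+\max_i|y_i|.
\end{gather*}
With $Q_i:=Q_{\Gamma_i^\delta}$, and $g_a:=\beta_a\partial_\nu\log|z-a|$ on the edges of $\sigma_a$, consider the convex functional
\begin{equation}\label{functional}
J(w,y):=\tfrac12\|\nabla w\|^2-\sum_{a\in S}Q_{\sigma_a}(g_aw)+\sum_{i=1}^m\big(2\pi y_i+Q_i(e^{w-y_i})\big)
\end{equation}
on $X$. Notice that $Q_{\sigma_a}(|g_a|)\lesssim\Delta$, and $1\leq Q_i(1)\leq P$.

We will compare with the following element $u^*=(w^*,y^*)\in X$, which is used only in the analysis. Let $y_i^*:=\log(r_i/r_1)$. In each class of nodes that are connected by stiff links, select a node $x$, and give $w^*$ the value $v(x)-\log r_1$ on the whole class.

By Lemma~\ref{approximation}, $|d_ev|\leq4\Delta\delta$ on stiff links. So the nodal values of $w^*-Iv+\log r_1$ are bounded by $P\delta$. In $\cE(w^*-Iv)$, a stiff link contributes $\lambda_e(d_ev)^2\leq16\Delta^2\delta$, and any other link at most $\delta^{-1}(P\delta)^2$. Using \eqref{spectral} and Lemma~\ref{approximation}, we find that
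\begin{equation}\label{wstar}
\|w^*-v+\log r_1\|_\infty\leq P\delta,\qquad\|\nabla(w^*-v)\|\leq P\delta^{1/2}.
\end{equation}

\begin{proposition}\label{consistency}
It holds that $|Q_i(e^{w^*-y_i^*})-2\pi|\leq P\delta^{1/2}$, $\|u^*\|_X\leq P$, $J(0)-J(u^*)\leq P$, and
\[
|J'(u^*)\xi|\leq P\delta^{1/2}\|\xi\|_X\quad(\xi\in X).
\]
\end{proposition}

\begin{proof}
By \eqref{bc} and \eqref{wstar}, $e^{w^*-y_i^*}=-(1+\cO(P\delta))\partial_\nu v$ on $\Gamma_i^\delta$. So Lemma~\ref{approximation} gives
\begin{equation}\label{ongamma}
\Big|Q_i(e^{w^*-y_i^*}\phi)+\int_{\Gamma_i^\delta}\phi\,\partial_\nu v\Big|\leq P\delta\|\phi\|_\infty\quad(\phi\in V).
\end{equation}
On the two sides at a vertex $a$ we have $\partial_\nu\log|z-a|=0$. Hence Lemma~\ref{corner} shows that $\int_{\Gamma_i\setminus\Gamma_i^\delta}|\partial_\nu v|\leq P\delta^{1/2}$. Now \eqref{bc} and \eqref{ongamma} with $\phi=1$ prove the first claim.

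In particular, $1\leq Q_i(e^{w^*-y_i^*})\leq7$. So on $\Gamma_i^\delta$, the function $w^*-y_i^*$ has maximum at least $-P$, and minimum at most $\log7$. Since $\|\nabla w^*\|\leq P$, and thus $\osc w^*\leq P$, and since $y_1^*=0$, the second and third claims follow.

For $\xi=(\phi,\eta)$ we have
\[
J'(u^*)\xi=\int_{\Omega_\delta}\nabla w^*\cdot\nabla\phi-\sum_aQ_{\sigma_a}(g_a\phi)+\sum_i\big(2\pi\eta_i+Q_i(e^{w^*-y_i^*}(\phi-\eta_i))\big).
\]
The terms with $\eta_i$ are bounded by the first claim. By \eqref{wstar} and Green's formula, the integral differs from $\int_{\partial\Omega_\delta}\phi\,\partial_\nu v$ by at most $P\delta^{1/2}\|\nabla\phi\|$. On $\Gamma_i^\delta$ we use \eqref{ongamma}. On $\sigma_a$, which has length $\lesssim\delta$, we use Lemma~\ref{approximation}, together with the bound $|\partial_\nu v-g_a|\lesssim\Delta\delta^{-1/2}$ from Lemma~\ref{corner}.
\end{proof}

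Because of crowding, individual values of $e^{w^*-y_i^*}$ can be exponentially small. The following stability result uses only a lower bound on their weighted sum.

\begin{proposition}\label{stability}
Let $u\in X$. If $J(u)\leq J(0)$, then $\|u\|_X\leq P$. If $J(u)\leq J(u^*)+\delta$, then $\|u-u^*\|_X\leq P\delta^{1/2}$.
\end{proposition}

\begin{proof}
Let $\psi(t):=e^t-1-t$, and note that $\psi(t)\geq\frac13\min(t^2,|t|)$. For any $(w,y)\in X$ and $\xi=(\phi,\eta)\in X$,
\begin{equation}\label{expansion}
J((w,y)+\xi)-J(w,y)=J'(w,y)\xi+\tfrac12\|\nabla\phi\|^2+\sum_iQ_i\big(e^{w-y_i}\psi(\phi-\eta_i)\big).
\end{equation}
Take $(w,y)=u^*$ and $\xi=u-u^*$, and let $t_i$ be the minimum of $|\phi-\eta_i|$ over the nodes on $\Gamma_i^\delta$. By Proposition~\ref{consistency}, the $i$th term of the last sum is at least $\frac13\min(t_i^2,t_i)$.

From $\eta_1=0$ we have $\|\phi\|_\infty\leq t_1+\osc\phi$, whereas $|\eta_i|\leq t_i+\|\phi\|_\infty$. So Lemma~\ref{oscillation} gives $\|\xi\|_X\leq P\max(\|\nabla\phi\|,t_1,\dots,t_m)$, and we arrive at
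\[
J(u)-J(u^*)\geq P^{-1}\min(\|\xi\|_X^2,\|\xi\|_X)-P\delta^{1/2}\|\xi\|_X.
\]
For $\|\xi\|_X\geq1$, the last term is absorbed by the first one. Both claims now follow, using the bounds on $\|u^*\|_X$ and $J(0)-J(u^*)$.
\end{proof}

\section{An iterative solver of nearly linear complexity}\label{sec:solver}
We extend the graph from Sect.~\ref{sec:discrete} by placing a vertex $o_i$ in the component of $\C\setminus\Ob$ that is bounded by $\Gamma_i$, and linking it to all nodes on $\Gamma_i^\delta$. Next we contract the stiff links, and delete loops. The result is a connected \emph{planar} multigraph $\cG$ with $\cO(np^4)$ links. By assigning the value $y_i$ to $o_i$, we identify $X$ with the functions on the vertices of $\cG$ that vanish at $o_1$.

\subsection{Convex problems on $\cG$}
We use two results on directed planar graphs with $k$ vertices.
\begin{enumerate}
\item If demands, capacities and costs are integers of modulus at most $U$, then a minimum cost flow can be computed in expected time $k\log^{\cO(1)}(kU)$ \cite{DGG}.
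\item If the arcs have real lengths and there is no negative cycle, then the distances from a given vertex can be computed in time $\cO(k\log^2k)$ \cite{KMW}.
\end{enumerate}
Parallel arcs are dealt with by subdividing them. The duality between potentials and flows in the next proof is classical, cf.\ \cite{AHO}.

\begin{proposition}\label{flow}
Let
\[
M(\xi):=\sum_{x\neq o_1}b_x\xi(x)+\sum_e\varphi_e(d_e\xi)\quad(\xi\in X),
\]
with sums over the vertices and links of $\cG$. Assume that $\sum_x|b_x|\leq1/\delta$, and that each $\varphi_e\colon\R\to[0,\infty)$ is convex, can be evaluated in $\cO(1)$ operations, and satisfies $\varphi_e(0)=0$ and $\varphi_e(\pm\delta^2)\leq P\delta^3$. Then in an expected number of $np^{\cO(1)}$ operations, one can find a $\xi\in X$ with
\[
M(\xi)\leq\tfrac12M(\xi')+P\delta^{3/2}\quad\text{for all }\xi'\in X\text{ with }\|\xi'\|_X\leq\delta^{-1/2}.
\]
\end{proposition}

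\begin{proof}
Let $\tau:=\delta^2$, $t_0:=0$, and $t_k:=2^{k-1}\tau$ for $1\leq k\leq L$, where $L\lesssim p$ is such that $t_L=\delta^{-1/2}$. Let $\tilde\varphi_e\geq\varphi_e$ be the piecewise linear interpolant of $\varphi_e$ at the points $\pm t_k$, extended by $+\infty$ outside $[-t_L,t_L]$. For $t\in[t_k,t_{k+1}]$ with $k\geq1$, convexity gives
\[
\frac{\tilde\varphi_e(t)}t\leq\frac{\varphi_e(t_{k+1})}{t_{k+1}}\leq\frac{\varphi_e(2t)}{2t}.
\]
Negative $t$ are treated alike, and $\tilde\varphi_e\leq P\delta^3$ on $[-\tau,\tau]$. So the functional $\widetilde M\geq M$ that is built from the $\tilde\varphi_e$ satisfies
\begin{equation}\label{half}
\widetilde M(\xi'/2)\leq\tfrac12M(\xi')+P\delta^3\quad(\|\xi'\|_X\leq\delta^{-1/2}).
\end{equation}

Each $\tilde\varphi_e$ is a combination of the functions $(\pm t-t_k)_+$ with coefficients in $[0,\infty]$, where $\infty\cdot0:=0$. By introducing one arc for each term, we can write
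\[
\widetilde M(\xi)=\sum_xb_x\xi(x)+\sum_{j=(x,x')}\gamma_j\big(\xi(x')-\xi(x)-\ell_j\big)_+,\qquad\ell_j\in\{t_0,\dots,t_L\}.
\]
The arcs $j$ form a planar network. Along each link of $\cG$, it has arcs with $\gamma_j=\infty$ in both directions.

Round the $b_x$ to multiples of $\tau$, choose $b_{o_1}$ such that $\sum_xb_x=0$, and put $\bar b:=\sum_x|b_x|$. Round also those $\gamma_j$ that do not exceed $\bar b$ to multiples of $\tau$. Each rounding takes $\cO(p)$ operations. Wherever $\widetilde M(\xi)$ is finite, the values of $\xi$ are bounded by $P\delta^{-1/2}$. So the rounding changes $\widetilde M$ by at most $P\delta^{3/2}$. In view of \eqref{half}, it suffices to minimize the rounded functional exactly.

Consider flows $f$ with $0\leq f_j\leq\gamma_j$ and net outflow $b_x$ at each $x$. Such flows exist. For any of them and any $\xi$,
\[
\widetilde M(\xi)\geq\sum_xb_x\xi(x)+\sum_{j=(x,x')}f_j\big(\xi(x')-\xi(x)-\ell_j\big)=-\sum_jf_j\ell_j,
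\]
with equality provided that
\begin{equation}\label{slackness}
\xi(x')-\xi(x)\leq\ell_j\ \text{ if }f_j<\gamma_j,\qquad\xi(x')-\xi(x)\geq\ell_j\ \text{ if }f_j>0.
\end{equation}
Since $\ell_j\geq0$, removing cycles from a flow does not increase its cost $\sum_jf_j\ell_j$, and an acyclic flow is bounded by $\bar b$. So a minimum cost flow $f$ for the capacities $\min(\gamma_j,\bar b)$ is also one for the capacities $\gamma_j$. After division by $\tau$, the data of the former problem are integers bounded by $\delta^{-4}$, and we compute $f$ by (1).

The residual network of $f$ for the capacities $\gamma_j$ has no negative cycle, and all its vertices can be reached from $o_1$. The distances from $o_1$, computed by (2), define a $\xi\in X$ that satisfies \eqref{slackness}.
\end{proof}

\subsection{Definition and analysis of the iteration}
Let $u=(w,y)\in X$. As a preconditioner we use the right-hand side of \eqref{expansion}, with the Dirichlet energy replaced by the graph energy:
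\[
M_u(\xi):=J'(u)\xi+\tfrac\kappa2\cE(\phi)+\sum_iQ_i\big(e^{w-y_i}\psi(\phi-\eta_i)\big)\quad(\xi=(\phi,\eta)\in X).
\]
By \eqref{spectral}, and since $\psi(\kappa^{-2}t)\leq\kappa^{-2}\psi(t)$, it holds that
\begin{equation}\label{sandwich}
\kappa^2M_u(\kappa^{-2}\xi)\leq J(u+\xi)-J(u)\leq M_u(\xi)\quad(\xi\in X).
\end{equation}
There is no restriction on the size of $\xi$, because the exponentials have not been linearized. Two-sided bounds of this type also underlie the iterative refinement for $\ell_p$-regression in \cite{AKPS}.

The functional $M_u$ has the form required in Proposition~\ref{flow}. On links between nodes, $\varphi_e(t)=\frac\kappa2\lambda_et^2$ with $\lambda_e\leq1/\delta$. On the link from $o_i$ to a node $x$, we have $\varphi_e=\mu_e\psi$, where $\mu_e$ is the product of $e^{w(x)-y_i}$ and the weight of $x$ in $Q_i$.

Now let $J(u)\leq J(0)$. Then $\|u\|_X\leq P$ by Proposition~\ref{stability}, and so \eqref{functional} shows that $\sum_e\mu_e\leq P$. Hence $\varphi_e(\pm\delta^2)\leq P\delta^3$ for all links. By \eqref{spectral}, the indicator function of a vertex of $\cG$ has $X$-norm at most $P\delta^{-1/2}$. Therefore the coefficients $b_x$ of $J'(u)$ satisfy $\sum_x|b_x|\leq P\delta^{-1/2}\leq1/\delta$. They can be computed in $np^{\cO(1)}$ operations, since the entries of the element stiffness matrices are integrals of polynomials in $(s,t)$. So Proposition~\ref{flow} applies to $M_u$.

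We start with $u_0:=0$. Given $u_k$, let $\xi_k$ be the result of Proposition~\ref{flow} for $M_{u_k}$. We set $u_{k+1}:=u_k+\xi_k$ if this decreases $J$, and $u_{k+1}:=u_k$ otherwise.

\begin{theorem}\label{solver}
For $k=\lceil4\kappa^2p\rceil$, the iterate $u_k=(w,y)$ is computed in an expected number of $np^{\cO(1)}$ operations, and it satisfies
\[
\|w-v+\log r_1\|_{L_\infty(\Omega_\delta)}+\max_i|y_i-\log(r_i/r_1)|\leq P\delta^{1/2}.
\]
\end{theorem}

\begin{proof}
All iterates satisfy $J(u_j)\leq J(0)$. So the iteration is well defined, its cost is as claimed, and $\xi':=\kappa^{-2}(u^*-u_j)$ satisfies $\|\xi'\|_X\leq P\leq\delta^{-1/2}$. From \eqref{sandwich} and Proposition~\ref{flow},
\[
J(u_{j+1})-J(u_j)\leq\tfrac12M_{u_j}(\xi')+P\delta^{3/2}\leq\frac{J(u^*)-J(u_j)}{2\kappa^2}+P\delta^{3/2}.
\]
Since $J(u_0)-J(u^*)\leq P$, induction gives
\[
J(u_k)-J(u^*)\leq\big(1-\tfrac1{2\kappa^2}\big)^kP+2\kappa^2P\delta^{3/2}\leq\delta.
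\]
An application of Proposition~\ref{stability} and \eqref{wstar} completes the proof.
\end{proof}

\section{Recovery of the conformal map}\label{sec:recovery}
It remains to pass from $v$ to $F$.

\begin{theorem}\label{main}
There are an absolute constant $C$ and a randomized algorithm with the following properties. Let $\Omega$ be a bounded domain whose boundary consists of any number of disjoint simple closed polygons with $n$ vertices in total. Let $z_0\in\Omega$, assume the scaling \eqref{scaling}, and let $\Delta\geq\diam\Omega$ and $\eps\in(0,\frac12)$. In an expected number of $\cO(n\log^C(n\Delta/\eps))$ operations, the algorithm returns numbers $\tilde c_i$ and $\tilde r_i$ with
\[
|\tilde c_i-c_i|\leq\eps,\qquad|\tilde r_i-r_i|\leq\eps r_i\quad(1\leq i\leq m).
\]
It also returns a data structure from which, in $\cO(\log^C(n\Delta/\eps))$ operations, one obtains $F(z)$ with error at most $\eps$ for any $z\in\Ob\setminus\{z_0\}$, and $F'(z)$ with error at most $\eps|F'(z)|$ for any $z\in\Ob\setminus S$.
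\end{theorem}

\begin{proof}
We compute $(w,y)$ from Theorem~\ref{solver}, and we build a point location structure with logarithmic query time \cite{Kirkpatrick} for $\cT$ together with the removed triangles. We also fix a spanning tree of the edges of $\cT$, rooted at a corner $z_*$ of $\sigma_{z_0}$.

The function $H(z):=F(z)-1/(z-z_0)$ vanishes at $z_0$. By \eqref{sizeF} and the maximum principle, it is bounded by $3$ on $B(z_0,1)$. So $|H'|\lesssim1$ on $B(z_0,\frac12)$, and
\begin{equation}\label{root}
H(z_*)=\cO(\delta),\qquad F'(z_*)=-(z_*-z_0)^{-2}(1+\cO(\delta^2)).
\end{equation}
For $z\neq a$ in a removed triangle at $a$, let $z^\circ\in\sigma_a$ lie on the ray from $a$ through $z$. By integrating the estimate of Lemma~\ref{corner}, we have
\begin{equation}\label{radial}
\log F'(z)=\log F'(z^\circ)+\beta_a\log\frac{|z-a|}{|z^\circ-a|}+\cO(\Delta\delta^{1/2}).
\end{equation}

\emph{The radii and $v$.} By comparing $w(z_*)$ with \eqref{root}, we obtain $\log r_1$ with error $P\delta^{1/2}$. Theorem~\ref{solver} and \eqref{radial} then give, with the same error bound, all $\log r_i$, as well as $v(z)$ for any $z\in\Ob\setminus S$. One evaluation of $v$ takes $p^{\cO(1)}$ operations.

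\emph{The function $F''/F'$.} Let $z\in T\in\cT$, and $\varsigma:=\delta^{1/4}h_T/\Delta$. By \eqref{graded} and Lemma~\ref{geometry}, one of the points $z\pm\varsigma$, and one of the points $z\pm\mathrm{i}\varsigma$, lie in the convex set $B_z\cap\Ob$. On this set, the second derivatives of $v$ are $\lesssim\Delta/h_T^2$ by Proposition~\ref{continuation} and Cauchy's estimate. So one-sided difference quotients yield $F''/F'=v_x-\mathrm{i}v_y$ at $z$, with an error
\[
\lesssim P\delta^{1/2}/\varsigma+\varsigma\Delta/h_T^2\leq P\delta^{1/4}/h_T.
\]

\emph{The derivative.} For a segment $[z,z']\subset T$, we apply the rule from \eqref{quadrature} to these approximate values. On the segment, $F''/F'$ differs from its Taylor polynomial of degree $p$ by $\lesssim\Delta\delta/h_T$. So we obtain the increment of $\log F'$ with error $P\delta^{1/4}$. Starting from \eqref{root} and summing along the tree, we compute and store $\log F'$, modulo $2\pi\mathrm{i}$, at all vertices of $\cT$. One further segment, and if necessary \eqref{radial}, give $F'(z)$ with relative error $P\delta^{1/4}$ at any $z\in\Ob\setminus S$.

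\emph{The map.} In the same way, we accumulate the increments of $H$ along segments $[z,z']\subset T$. If $|z-z_0|\leq\delta^{1/8}$, then $h_T\leq\delta^{1/8}$. The increment is then $\cO(\delta^{1/8})$, and we replace it by zero. Otherwise, Proposition~\ref{continuation} gives $|F_z'|\lesssim\delta^{-1/8}/\rho(z)$ on $B(z,\rho(z)/4)$. Quadrature of the approximate values of $F'$ then yields $F(z')-F(z)$ with an error $\lesssim\delta^{-1/8}(P\delta^{1/4}+2^{-p})$, and we subtract the exact increment of $1/(\,\cdot-z_0)$. Thus we obtain $H$, and so $F$, on $\Omega_\delta$ with error $P\delta^{1/8}$. On the removed triangles at a vertex, $F$ varies by $\cO(\delta^{1/2})$ by Lemma~\ref{corner}. On those at $z_0$, we have $H=\cO(\delta)$.

\emph{The centres.} At any $z\in\Gamma_i^\delta$, with the normal $\nu$ viewed as a complex number, it holds that $c_i=F(z)+r_i\nu F'(z)/|F'(z)|$. Since $r_i\leq2$, this gives $c_i$ with error $P\delta^{1/8}$.

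For $K$ in \eqref{parameters} large enough, all errors are at most $\eps$. The expected cost of the construction is $np^{\cO(1)}$, and the cost of a query is $p^{\cO(1)}$.
\end{proof}

\begin{remark}
Randomness enters only through the flow algorithm of \cite{DGG}. The exponent $C$ that results from our proof is large. We have made no attempt to optimize it, and we make no claim about practical performance. We do not know whether the dependence on $\log\Delta$ can be removed, as it can for $m=1$ by \cite{Bishop}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKPS}
D.~Adil, R.~Kyng, R.~Peng, and S.~Sachdeva, \emph{Iterative refinement for $\ell_p$-norm regression}, Proc. SODA 2019, 1405--1424.

\bibitem{AHO}
R.K.~Ahuja, D.S.~Hochbaum, and J.B.~Orlin, \emph{Solving the convex cost integer dual network flow problem}, Management Sci. \textbf{49} (2003), 950--964.

\bibitem{ADM}
V.V.~Andreev, D.~Daniel, and T.H.~McNicholl, \emph{Computing conformal maps onto circular domains}, arXiv:1307.6535.

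\bibitem{BMR}
M.~Bern, S.~Mitchell, and J.~Ruppert, \emph{Linear-size nonobtuse triangulation of polygons}, Discrete Comput. Geom. \textbf{14} (1995), 411--428.

\bibitem{Bishop}
C.J.~Bishop, \emph{Conformal mapping in linear time}, Discrete Comput. Geom. \textbf{44} (2010), 330--428.

\bibitem{BHV}
E.G.~Boman, B.~Hendrickson, and S.~Vavasis, \emph{Solving elliptic finite element systems in near-linear time with support preconditioners}, SIAM J. Numer. Anal. \textbf{46} (2008), 3264--3284.

\bibitem{Crowdy}
D.~Crowdy, \emph{The Schwarz--Christoffel mapping to bounded multiply connected polygonal domains}, Proc. R. Soc. A \textbf{461} (2005), 2653--2678.

\bibitem{DEP}
T.K.~DeLillo, A.R.~Elcrat, and J.A.~Pfaltzgraff, \emph{Schwarz--Christoffel mapping of multiply connected domains}, J. Anal. Math. \textbf{94} (2004), 17--47.

\bibitem{DGG}
S.~Dong, Y.~Gao, G.~Goranci, Y.T.~Lee, R.~Peng, S.~Sachdeva, and G.~Ye, \emph{Nested dissection meets IPMs: planar min-cost flow in nearly-linear time}, Proc. SODA 2022; arXiv:2205.01562.

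\bibitem{DLQ}
S.~Dong, Y.T.~Lee, and K.~Quanrud, \emph{Computing circle packing representations of planar graphs}, Proc. SODA 2020; arXiv:1911.00612.

\bibitem{Fejer}
L.~Fej\'er, \emph{Bestimmung derjenigen Abszissen eines Intervalles, f\"ur welche die Quadratsumme der Grundfunktionen der Lagrangeschen Interpolation im Intervalle ein m\"oglichst kleines Maximum besitzt}, Ann. Scuola Norm. Sup. Pisa (2) \textbf{1} (1932), 263--276.

\bibitem{GB}
B.~Guo and I.~Babu\v{s}ka, \emph{The $h$-$p$ version of the finite element method. Part 1}, Comput. Mech. \textbf{1} (1986), 21--41.

\bibitem{Henrici}
P.~Henrici, \emph{Applied and computational complex analysis, Vol.~3}, Wiley, 1986.

\bibitem{Kirkpatrick}
D.~Kirkpatrick, \emph{Optimal search in planar subdivisions}, SIAM J. Comput. \textbf{12} (1983), 28--35.

\bibitem{KMW}
P.N.~Klein, S.~Mozes, and O.~Weimann, \emph{Shortest paths in directed planar graphs with negative lengths: a linear-space $O(n\log^2n)$-time algorithm}, ACM Trans. Algorithms \textbf{6} (2010), Art.~30.

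\bibitem{Koebe}
P.~Koebe, \emph{Abhandlungen zur Theorie der konformen Abbildung. VI}, Math. Z. \textbf{7} (1920), 235--301.

\bibitem{Nasser}
M.M.S.~Nasser, \emph{Fast computation of the circular map}, Comput. Methods Funct. Theory \textbf{15} (2015), 187--223.

\bibitem{Orszag}
S.A.~Orszag, \emph{Spectral methods for problems in complex geometries}, J. Comput. Phys. \textbf{37} (1980), 70--92.

\bibitem{OPS}
B.~Osgood, R.~Phillips, and P.~Sarnak, \emph{Extremals of determinants of Laplacians}, J. Funct. Anal. \textbf{80} (1988), 148--211.

\bibitem{Pommerenke}
Ch.~Pommerenke, \emph{Univalent functions}, Vandenhoeck \& Ruprecht, 1975.

\bibitem{SH}
M.~Schiffer and N.S.~Hawley, \emph{Connections and conformal mapping}, Acta Math. \textbf{107} (1962), 175--274.

\end{thebibliography}
\end{document}
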